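\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref,enumitem}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\hfhat}{\widehat{\mathit{HF}}}
\newcommand{\hmtilde}{\widetilde{\mathit{HM}}}
\newcommand{\hmfrom}{\widehat{\mathit{HM}}_\bullet}
\newcommand{\cpbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\spc}{\operatorname{Spin}^c}
\newcommand{\SW}{\mathit{SW}}
\newcommand{\ts}{\tau^\sharp}

\title{Floer homology, concordance, and the characteristic}
\author{Claude}
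\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Ozsv\'ath--Szab\'o concordance invariant $\tau$ depends on the characteristic of the coefficient field. Its values in different characteristics can be prescribed freely, even on topologically slice knots, provided that all but finitely many equal the value over $\Q$. The same is true of the correction terms of homology spheres. We also show that the instanton invariant $\ts$ differs from $\tau$ in every positive characteristic; in characteristic $2$ this disproves a conjecture of Baldwin and Sivek. These results come from a construction which turns any simply connected $4$-manifold bounded by a rational homology sphere into a Whitehead double, whose tau invariants record the Floer theories in which the $4$-manifold has a nonzero relative invariant.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

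The concordance invariant $\tau$ \cite{os-tau} and the correction term $d$ \cite{os-graded} are the basic numerical invariants extracted from Heegaard Floer homology. Their definitions require a coefficient field, of which only the characteristic matters. For $p$ zero or prime we write
\[ \tau_p(K) \quad\textrm{and}\quad d_p(Y) \]
for the invariants defined over $\F_p$, where $\F_0:=\Q$. Whether they really depend on $p$ is a basic question about the theory, and we know of no earlier example in which two of them differ.

Baldwin and Sivek \cite{bs-concordance} used framed instanton homology over $\C$ to define another concordance homomorphism $\ts$. They showed that it agrees with $\tau$ on homogeneous knots and on quasipositive knots. Taking Heegaard Floer homology over $\F_2$, they conjectured \cite[Conjecture~5.6]{bs-concordance} that
\begin{equation}\label{eq:conj}
\ts(K)=\tau_2(K)\quad\textrm{for every knot }K\subset S^3.
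\end{equation}

In this paper we disprove \eqref{eq:conj}, and we determine exactly how $\tau_p$ and $d_p$ can vary with $p$. The reason that they vary is four-dimensional: we show that tau invariants of knots detect the divisibility of Seiberg--Witten invariants.

\subsection{Concordance invariants}

Our main result is the following.

\begin{theorem}\label{thm:main}
For every finite set $P$ of primes, there is an untwisted Whitehead double $K_P\subset S^3$ such that
\[ \ts(K_P)=\tau_0(K_P)=1 \quad\textrm{and}\quad \tau_p(K_P)=\begin{cases}0,&p\in P\\ 1,&p\notin P.\end{cases} \]
\end{theorem}

These knots have genus one. They have trivial Alexander polynomial, so they are topologically slice \cite{fq}. The next corollary is immediate.

\begin{corollary}\label{cor:conj}
The conjecture \eqref{eq:conj} is false. More generally, $\ts$ is not a linear combination of the invariants $\tau_p$ with $p$ prime.
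\end{corollary}

\begin{remark}
Our examples satisfy $\ts=\tau_0$, and we do not decide whether this equality always holds. In particular, they do not contradict Kronheimer and Mrowka's conjecture \cite{km-excision} that $I^\#(Y;\C)\cong\hfhat(Y;\C)$. By \cite[Proposition~1.24]{bs-concordance}, they do show that
\[ \dim_\C I^\#(Y;\C)\neq\dim_{\F_2}\hfhat(Y;\F_2) \]
for some integer surgery $Y$ on a knot in $S^3$.
\end{remark}

Call a family of integers $(n_p)$, indexed by zero and the primes, \emph{almost constant} if $n_p=n_0$ for all but finitely many $p$.

\begin{theorem}\label{thm:tau-geography}
A family $(n_p)$ has the form $(\tau_p(K))$ for a knot $K\subset S^3$ if and only if it is almost constant. In that case $K$ can be chosen topologically slice, with $\ts(K)=n_0$.
\end{theorem}

Thus $\tau_0,\tau_2,\tau_3,\tau_5,\dots$ are linearly independent. Moreover, for each prime $p$ there are knots for which $\tau_p$ gives an arbitrarily large lower bound on slice genus, while $\ts$ and every other $\tau_q$ vanish.

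\subsection{Homology cobordism}

Surgery on the knots of Theorem~\ref{thm:main} gives the corresponding result for correction terms.

\begin{theorem}\label{thm:d-geography}
A family $(n_p)$ has the form $(\frac12d_p(Y))$ for an integer homology sphere $Y$ if and only if it is almost constant.
\end{theorem}

Each $d_p$ is additive, and is an invariant of rational homology cobordism between integer homology spheres \cite{os-graded}. The almost constant families form a free abelian group of infinite rank, so we have:

\begin{corollary}\label{cor:summand}
The correction terms split off a $\Z^\infty$ summand from the integer homology cobordism group $\Theta^3_\Z$, and also from its image in the rational homology cobordism group.
\end{corollary}

The existence of such a summand in $\Theta^3_\Z$ is due to Dai--Hom--Stoffregen--Truong \cite{dhst}, whose proof uses involutive Floer homology.

\subsection{From 4-manifolds to knots}

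We work with a family of Floer theories $H_*$, in which $*$ is $\sharp$, zero, or a prime:
\[ H_\sharp(Y)=I^\#(Y;\C)\quad\textrm{and}\quad H_p(Y)=\hmtilde(Y;\F_p). \]
The second is the monopole counterpart of $\hfhat(Y;\F_p)$. We write $\tau_*$ for the corresponding invariant, $\ts$ or $\tau_p$.

A compact, simply connected $4$-manifold $W$ with connected boundary has relative invariants in $H_*(\partial W)$. They are indexed by $\spc$ structures in the monopole case, and by an analogue of these in the instanton case. We say that $W$ is \emph{visible} in $H_*$ if one of them is nonzero; see Definition~\ref{def:visible}. The following theorem says that visibility is always recorded by the tau invariant of a knot, and that one knot serves for all of the theories at once.

\begin{theorem}\label{thm:encode}
Let $W$ be a compact, simply connected $4$-manifold whose boundary is a rational homology sphere. There is an untwisted Whitehead double $K_W\subset S^3$ such that, for every $*$,
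\[ \tau_*(K_W)=\begin{cases}1,&W\textrm{ is visible in }H_*\\ 0,&\textrm{otherwise.}\end{cases} \]
\end{theorem}

The proof has two steps. We first replace $W$ by the trace of a framed link whose visibility is unaffected when all framings are raised by two. We then place this link on a Seifert surface $F$, with the intermediate framings, and show that its trace is visible exactly when $\tau_*(\partial F)=g(F)$. Doubling a suitable connected sum then reduces the genus to one.

We deduce Theorem~\ref{thm:main} by applying Theorem~\ref{thm:encode} to the complement of a nucleus in a Fintushel--Stern link surgery manifold whose Seiberg--Witten invariants have greatest common divisor $n$. To see that this complement is visible in instanton theory, we prove a weak form of the Morgan--Mrowka--Szab\'o torus surgery formula \cite{mms} for $I^\#$. No case of Witten's conjecture is assumed. The resulting knots are very large, and we do not exhibit diagrams for them.

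\subsection{Earlier work}

Rasmussen's $s$ invariant is known to depend on the characteristic, by a computation of Seed reported in \cite{lipshitz-sarkar}; Lewark and Zibrowius \cite{lewark-zibrowius} studied this dependence using Whitehead doubles. Torsion in Heegaard Floer homology was found by Jabuka and Mark \cite{jabuka-mark}, though torsion alone does not force $\tau$ or $d$ to vary. Fr\o yshov \cite{froyshov} defined monopole versions of $d_p$ for all $p$, and Li and Ye \cite{li-ye} studied framed instanton homology of surgeries over arbitrary fields.

It is well known that a nonzero cobordism map constrains $\tau$; see Hedden--Raoux \cite{hedden-raoux}. Theorem~\ref{thm:encode} provides a converse. The second step of its proof is a many-component analogue of the threshold behavior of twisted doubles found by Livingston--Naik \cite{livingston-naik} and Hedden \cite{hedden}; compare also \cite{chs}. It uses two borrowed ideas: the trace embeddings of \cite[\S5]{bs-concordance}, and the observation from \cite{os-symplectic} that Lefschetz handles induce isomorphisms in extremal gradings.

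\subsection{Organization}

In \S\ref{sec:background} we collect the properties of $H_*$ that we need. We carry out the two steps above in \S\ref{sec:handles} and \S\ref{sec:knots}, proving Theorem~\ref{thm:encode}. We construct our $4$-manifolds in \S\ref{sec:examples} and study their instanton invariants in \S\ref{sec:torus}. Theorems~\ref{thm:main}, \ref{thm:tau-geography}, and \ref{thm:d-geography} are proved in \S\ref{sec:proofs}.

\subsection{Conventions}

Manifolds are smooth, compact, and oriented. We write $T$ for the right-handed trefoil, $-K$ for the reversed mirror of $K$, and $mK$ for the $m$-fold connected sum. The trace $X(C,f)$ of a link $C\subset S^3$ with framings $f=(f_i)$ is the union of $B^4$ and the corresponding $2$-handles. We write $f\pm1$ for the framings $(f_i\pm1)$. Blow-ups are connected sums with $\cpbar$.

\section{Background on framed Floer homologies}\label{sec:background}

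In this section, we state the results on which the paper relies, in a form which applies to all of the theories $H_*$. We use monopole rather than Heegaard Floer cobordism maps because their foundations over $\Z$ are complete \cite{km-book}. We will never need to compare the two kinds of maps.

\subsection{Cobordism maps}

Let $X:Y_0\to Y_1$ be a cobordism with $b_1(X)=0$, equipped with a framed path between basepoints. In each theory it induces maps
\[ F_{X,s}:H_*(Y_0)\to H_*(Y_1), \]
defined up to sign and indexed by what we will call \emph{labels} $s$. Each label evaluates on classes $h\in H_2(X;\Z)$, with $s(h)\equiv h\cdot h\pmod 2$.

For $H_p$, a label is a $\spc$ structure and $s(h)=\langle c_1(s),h\rangle$. Recall that $\hmtilde$ is the homology of the mapping cone of $U$ \cite[\S8]{bloom}. It fits into an exact triangle
\begin{equation}\label{eq:tilde}
\dots\to\hmfrom(Y)\xrightarrow{U}\hmfrom(Y)\to\hmtilde(Y)\to\dots
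\end{equation}
which is natural under cobordisms.

For $H_\sharp$, a label is a homomorphism $H_2(X;\Z)\to\Z$ satisfying the congruence above. Given a surface $\omega\subset X$ specifying a bundle, let $I^\#(X,\omega)(h^k)$ denote the cobordism map with $\mu(h)^k$ inserted. Baldwin and Sivek \cite[Theorem~1.16 and \S\S5--7]{bs-lspace} construct maps $I^\#(X,\omega;s)$, only finitely many of them nonzero, such that
\begin{equation}\label{eq:structure}
\sum_{k\geq0}\frac{1}{k!}\,I^\#(X,\omega)(h^k)=e^{h\cdot h/2}\sum_se^{s(h)}I^\#(X,\omega;s).
\end{equation}
Adding a closed oriented surface to $\omega$ changes each $I^\#(X,\omega;s)$ at most by a sign. We omit $\omega$ when it is empty, and set $F_{X,s}=I^\#(X;s)$.

The theories share the following properties.

\begin{enumerate}[label=(H\arabic*),leftmargin=*]
\item\label{h:dim} On rational homology spheres, $\dim H_*$ is multiplicative under connected sum. It equals $|H_1|$ for $S^3$ and for lens spaces.

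\item\label{h:comp} If $X=X_1\cup_YX_2$ with $b_1(X_i)=0$, then $F_{X_2,s_2}\circ F_{X_1,s_1}$ is a signed sum of the $F_{X,s}$ over the labels $s$ restricting to $s_1$ and $s_2$. If $b_1(Y)=0$ then there is at most one such label.

\item\label{h:blowup} Let $E$ denote the exceptional sphere of a blow-up. If $b_1(Y)=0$, then $(Y\times I)\#\cpbar$ with $s(E)=1$ or with $s(E)=-1$ induces an automorphism of $H_*(Y)$. (For $H_p$ we sum here over the $\spc$ structures on $Y$.) If $X$ has incoming end $S^3$ and $s(E)\neq\pm1$, then $F_{X\#\cpbar,s}=0$.

\item\label{h:adj} If $F_{X,s}\neq0$, then every closed, connected surface $S\subset X$ with positive genus and $S\cdot S>0$ satisfies
\[ |s(S)|+S\cdot S\leq2g(S)-2. \]
The same holds for $I^\#(X,\omega;s)$ with any $\omega$.

\item\label{h:tri} For a framed knot $K$ in any closed $3$-manifold $Y$, there is an exact triangle
\[ \dots\to H_*(Y)\to H_*(Y_k(K))\to H_*(Y_{k+1}(K))\to\dots. \]
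We call its maps \emph{triangle maps}. For $H_p$, each is a signed sum of the $\spc$ components of a $2$-handle cobordism map. For $H_\sharp$, each is a $2$-handle cobordism map for a bundle whose class on both ends is zero mod $2$.

\item\label{h:surf} A class $[R]\in H_2(Y;\Z)$ determines a splitting $H_*(Y)=\bigoplus_jH_*(Y,R,j)$. If $R$ is connected of genus $g\geq1$, then the summands with $|j|>2g-2$ vanish. Triangle maps for a knot disjoint from $R$ preserve $j$. If $Y$ is the outgoing end of $X$, then $F_{X,s}$ takes values in $H_*(Y,R,s(R))$.
\end{enumerate}

For $H_\sharp$, properties \ref{h:dim} and \ref{h:tri} are in \cite{scaduto} and \cite[\S2.2]{bs-concordance}. The others are in \cite[Theorem~1.16 and \S2]{bs-lspace}, where the splitting is into generalized eigenspaces of $\mu(R)$.

For $H_p$, the isomorphism of Kutluhan--Lee--Taubes \cite{klt} over $\Z$ and the universal coefficient theorem give
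\begin{equation}\label{eq:klt}
\dim H_p(Y)=\dim\hfhat(Y;\F_p)
\end{equation}
for rational homology spheres, and hence \ref{h:dim}. Properties \ref{h:comp}, \ref{h:blowup}, and \ref{h:surf} come from the composition law, blow-up formula, and adjunction inequality of \cite{km-book}, together with \eqref{eq:tilde}. Property \ref{h:adj} has the usual proof: one blows up until $S$ has square zero, and if the inequality fails then there are no solutions once the neck $S^1\times S$ is long. The triangle \ref{h:tri} is proved in \cite{kmos,bloom} for $p=2$. Qiu and Ye \cite{qiu-ye} prove it over $\Z$, by an argument at the chain level which therefore applies to every $\F_p$. We do not need their result in order to disprove \eqref{eq:conj}.

\subsection{The tau invariants}

Each $\tau_*$ is an integer-valued concordance homomorphism, with $|\tau_*|\leq g$ and $\tau_*(T)=1$ \cite{os-tau,bs-concordance}; the integrality of $\ts$ is proved in \cite{glw}. Changing a positive crossing to a negative one does not increase $\tau_*$ \cite{livingston,bs-concordance}. Our only means of computing $\tau_*$ will be the following.

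\begin{theorem}[\cite{bs-concordance,os-rational}]\label{thm:nu}
For every knot $K\subset S^3$ there are integers $r_*(K)$ and $\nu_*(K)$ such that $|\nu_*(K)-2\tau_*(K)|\leq1$ and
\[ \dim H_*(S^3_n(K))=r_*(K)+|n-\nu_*(K)| \]
for all integers $n\neq0$.
\end{theorem}

For $H_\sharp$ this is \cite[Theorem~1.1 and Proposition~5.4]{bs-concordance}. For $H_p$ it follows from \eqref{eq:klt} and \cite[Proposition~9.6]{os-rational}, as explained in \cite[\S10]{bs-concordance}. The surgery formula used there holds over $\Z$, so the calculation is the same over every field.

\subsection{Visible 4-manifolds}

From here until the end of \S\ref{sec:knots} we fix a theory and drop the subscript $*$. \emph{None of our topological choices will depend on the theory.}

\begin{definition}\label{def:visible}
Let $W$ be a simply connected $4$-manifold with connected boundary, viewed as a cobordism from $S^3$ by removing a ball. Its \emph{relative invariants} are the elements $F_{W,s}(1)\in H(\partial W)$, where $1$ generates $H(S^3)$. We call $W$ \emph{visible} if one of them is nonzero.
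\end{definition}

\begin{lemma}\label{lem:visible}
Let $W$ and $W'$ be as in Definition~\ref{def:visible}.
\begin{enumerate}[label=(\alph*)]
\item $W$ is visible if and only if $W\#\cpbar$ is.
\item If $W\subset W'$, with $W'$ visible and $b_1(\partial W)=0$, then $W$ is visible.
\item Suppose that $W'$ is built from $W$ by attaching $2$-handles. If the composite of the corresponding triangle maps is nonzero on a relative invariant of $W$, then $W'$ is visible.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from \ref{h:comp} and \ref{h:blowup}. Part (c) for $H_p$ follows from the composition law, which in monopole theory needs no hypothesis on $b_1$.

For $H_\sharp$, equation \eqref{eq:structure} shows that the relative invariants of $W$ have the same span as the elements $I^\#(W)(h^k)$. The hypothesis of (c) therefore gives $I^\#(W',\omega)(h^k)\neq0$ for some $h$ and $k$, and for some $\omega$ whose boundary is null-homologous mod $2$. Since $W'$ is simply connected, we can replace $\omega$ by a closed oriented surface in the same mod $2$ class. Then some $I^\#(W',\omega;s)=\pm F_{W',s}$ is nonzero, by \eqref{eq:structure}.
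\end{proof}

\section{Handle attachments and visibility}\label{sec:handles}

The goal of this section is to replace a $4$-manifold by the trace of a link with some room to spare in its framings.

\begin{proposition}\label{prop:room}
Let $W$ be a simply connected $4$-manifold bounded by a rational homology sphere. There is a nonempty framed link $(C,f)$ in $S^3$ such that both $X(C,f\pm1)$ are bounded by rational homology spheres, and such that in every theory
\[ X(C,f-1)\textrm{ is visible}\ \Longrightarrow\ W\textrm{ is visible}\ \Longrightarrow\ X(C,f+1)\textrm{ is visible}. \]
\end{proposition}

\subsection{Three kinds of handle}

In the next three lemmas, $W$ is a visible $4$-manifold whose boundary $Y$ is a rational homology sphere. Each lemma describes a $2$-handle which can be attached without losing visibility.

\begin{lemma}\label{lem:negative}
Let $K\subset Y$ be a framed knot. If $k$ is less than a constant depending only on $(Y,K)$, then attaching a $k$-framed handle to $W$ along $K$ gives a visible manifold.
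\end{lemma}

\begin{proof}
Let $d$ be the order of $[K]$ in $H_1(Y)$, and fix a rational Seifert surface for $K$. Consider the cobordism $Y_{k+1}(K)\to Y$ in \ref{h:tri}. In the $3$-sphere which bounds its $2$-handle, the boundary of the Seifert surface is a torus link with parameters $d$ and $d|k|+O(1)$. Capping it off with the fiber of this link gives a closed surface $S$, and as $k\to-\infty$ we have
\[ S\cdot S=d^2|k|+O(1)\quad\textrm{and}\quad 2g(S)=d(d-1)|k|+O(1). \]
After adding a handle to $S$ if necessary, we see from \ref{h:adj} that the triangle map of this cobordism vanishes for $k\ll0$. The map $H(Y)\to H(Y_k(K))$ is then injective, and Lemma~\ref{lem:visible}(c) applies.
\end{proof}

\begin{lemma}\label{lem:local}
Let $J\subset S^3$ be a knot and suppose that $1\leq n<\nu(J)$. Then the boundary connected sum $W\natural X(J,n)$ is visible.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:nu} and \ref{h:dim}, we have
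\[ \dim H(Y\#S^3_{n+1}(J))=\dim H(Y\#S^3_n(J))-\dim H(Y). \]
By exactness the triangle map $H(Y)\to H(Y\#S^3_n(J))$ is injective, so Lemma~\ref{lem:visible}(c) applies again.
\end{proof}

For $N\geq1$, let $L_N$ be $N$-surgery on the unknot. Let
\[ G:Y'\#L_N\to Y' \]
be the cobordism given by a $0$-framed handle along a meridian of this unknot. It contains a sphere of square $-N$.

\begin{lemma}\label{lem:lens}
If $Y=Y'\#L_N$, then $W\cup G$ is visible.
\end{lemma}

\begin{proof}
Let $A:Y'=Y'\#L_1\to Y'\#L_N$ be the cobordism given by $N-1$ meridians of the unknot, each with framing $-1$. Then
\[ A\cup G\cong(Y'\times I)\#N\cpbar. \]
We orient the exceptional spheres so that $A$ carries the classes $E_i-E_{i+1}$ and $G$ carries $E_1+\dots+E_N$.

For $1\leq j\leq N$, let $s_j$ take the value $1$ on $E_1,\dots,E_j$ and $-1$ on the other $E_i$. Let $a_j$ and $g_j$ be the maps induced by $A$ and $G$ with the restrictions of $s_j$, summed over the $\spc$ structures on $Y'$ in the monopole case. Then $g_ja_j$ is an automorphism of $H(Y')$, by \ref{h:comp} and \ref{h:blowup}.

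A label which agrees with $s_j$ on $A$ differs from it by the same even integer on every $E_i$. Its value on $\sum E_i$ is thus congruent to $2j-N$ modulo $2N$, and so $g_ka_j=0$ for $k\neq j$. It follows that
\[ (g_1,\dots,g_N):H(Y'\#L_N)\to H(Y')^{\oplus N} \]
is surjective, and hence injective by \ref{h:dim}. Some $g_j$ is therefore nonzero on a relative invariant of $W$, and we conclude by \ref{h:comp}.
\end{proof}

\subsection{Traces of cables}

We next pass from $W$ to the trace of a link. The following lemma is an exercise in Kirby calculus, for which we claim no originality.

\begin{lemma}\label{lem:no-one-handles}
If $W$ is simply connected with connected boundary, then some blow-up of $W$ is the trace of a framed link in $S^3$.
\end{lemma}

\begin{proof}
Take a handle decomposition with one $0$-handle and no $4$-handles. Let $M$ be the level just above the $1$-handles. The attaching circles of the $2$-handles normally generate $\pi_1(M)$. Choose a knot $J_0\subset M$ which meets the belt sphere of some $1$-handle once.

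Blowing up adds a $2$-handle along an unknot $J$. By sliding $J$ over the other $2$-handles we can make it freely homotopic to $J_0$ in $M$. Finitely many crossing changes of $J$ with itself then make it isotopic to $J_0$.

Each crossing is a right-handed half twist about one of its two axes, so it can be changed by inserting a left-handed full twist. We achieve this by blowing up once more and sliding both strands over the new handle. At the end of this process, $J$ cancels the $1$-handle.

In this way we remove all of the $1$-handles, adding only $2$-handles. The same argument for the dual decomposition, built on $\partial W\times I$, removes the $3$-handles.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:room}]
By Lemmas~\ref{lem:visible}(a) and \ref{lem:no-one-handles}, we may assume that $W$ is the trace of a link $K_1\cup\dots\cup K_g$ with framings $t_i$, where $g\geq1$. The linking matrix $\Lambda$ is nonsingular. Given large integers $N_i$, let $C_i$ be the $(N_i,N_it_i+1)$-cable of $K_i$, and set
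\[ f_i=N_i(N_it_i+1)+1. \]
Thus $f_i-1$ is the framing which $C_i$ inherits from $\partial N(K_i)$. After dividing the $i$th row and column by $N_i$ for each $i$, the linking matrices of $(C,f\pm1)$ tend to $\Lambda$ as the $N_i$ tend to infinity. They are therefore nonsingular when all $N_i$ are large.

The knot $C_i$ is obtained from a meridian $m_i$ of $K_i$ by sliding it over $K_i$ a total of $N_i$ times. This turns the framing $a$ on $m_i$ into the framing $a+2N_i+N_i^2t_i$ on $C_i$. Hence the manifolds
\begin{align*}
W_-&=W\cup\{\textrm{handles along the }m_i\textrm{ with framings }{-N_i}\},\\
W_+&=W\cup\{\textrm{handles along the }m_i\textrm{ with framings }2-N_i\}
\end{align*}
can also be built from $X(C,f-1)$ and $X(C,f+1)$ respectively, by attaching $t_i$-framed handles along the $K_i$.

We choose $N_1,N_2,\dots,N_g$ in turn, so large that Lemma~\ref{lem:negative} applies to each handle of $W_+\setminus W$ and each new boundary is a rational homology sphere. If $W$ is visible then so is $W_+$, and hence so is $X(C,f+1)$ by Lemma~\ref{lem:visible}(b).

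For the other implication, recall that surgery on a cable with its torus framing splits off a lens space. This summand is obtained by filling the solid torus $N(K_i)$ along $C_i$, and it contains $K_i$ as the core of a Heegaard solid torus. Both the summand and the handle along $K_i$ are determined by $N(K_i)$ and its framing. We may thus identify them by taking $K_i$ to be a $0$-framed unknot, in which case $C_i$ is an $N_i$-framed unknot. We find that the summand is $L_{N_i}$, and that the handle is the cobordism $G$, whose sphere is the one given by $m_i$.

If $X(C,f-1)$ is visible, then $g$ applications of Lemma~\ref{lem:lens} now show that $W_-$ is visible. By Lemma~\ref{lem:visible}(b), so is $W$.
\end{proof}

\section{Knots from 4-manifolds}\label{sec:knots}

In this section, we prove Theorem~\ref{thm:encode} by placing the link of Proposition~\ref{prop:room} on a Seifert surface.

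\begin{definition}\label{def:adapted}
Let $(C,f)$ be a framed link in $S^3$ with $g$ components. Let $F\subset S^3\setminus C$ be a Seifert surface of genus $g$ for a knot. We say that $F$ is \emph{adapted} to $(C,f)$ if:
\begin{enumerate}[label=(\roman*)]
\item $F$ contains $g$ disjoint nonseparating curves which, with their surface framings, form a link isotopic in $S^3$ to $(C,f)$; and
\item in $\partial X(C,f+1)$, the surface $F$ lies in a ball, where it is the fiber surface of $gT$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:adapted}
Every nonempty framed link has an adapted surface. For a $0$-framed knot $J$, there is one whose boundary is the untwisted positive Whitehead double of $J$.
\end{lemma}

\begin{proof}
Let $C_i'$ be the $(f_i+1)$-framed pushoff of $C_i$. Take a thin annulus with core $C_i'$ and framing $f_i$, and plumb a small positive Hopf band onto it. The result is a genus one surface $F_i$, bounded by the $f_i$-twisted positive Whitehead double of $C_i$.

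In $\partial X(C,f+1)$, the curves $C_i'$ bound disjoint disks, and the annuli have framing $-1$ relative to these disks. Each annulus is thus a positive Hopf band there, so the $F_i$ are fiber surfaces of $T$ lying in disjoint balls. We form their boundary connected sum along $g-1$ arcs, which we choose to miss the cores of the surgery tori. The resulting surface lies in $S^3\setminus C$ and has both properties.
\end{proof}

\begin{proposition}\label{prop:sandwich}
Let $F$ be adapted to $(C,f)$, with boundary $K$ and genus $g$. Suppose that both $X(C,f\pm1)$ are bounded by rational homology spheres. Then
\[ X(C,f+1)\textrm{ is visible}\ \Longrightarrow\ \tau(K)=g\ \Longrightarrow\ X(C,f-1)\textrm{ is visible}. \]
\end{proposition}

Both implications rely on the following lemma.

\begin{lemma}\label{lem:extremal}
Let $J\subset S^3$ bound a Seifert surface of genus $h\geq2$. Then $X(J,2h-2)$ is visible if and only if $\nu(J)\geq2h-1$. In that case its only nonzero relative invariant is the one whose label evaluates to zero on $H_2$.
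\end{lemma}

\begin{proof}
The homology of the trace is generated by a surface of genus $h$ and square $2h-2>0$. By \ref{h:adj}, only the label which vanishes on this surface can give a nonzero map. The trace is therefore visible if and only if its triangle map is nonzero. By exactness, this happens if and only if
\[ \dim H(S^3_{2h-1}(J))=\dim H(S^3_{2h-2}(J))-1. \]
Theorem~\ref{thm:nu} says that this is equivalent to $\nu(J)\geq2h-1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sandwich}]
Suppose first that $X(C,f+1)$ is visible. We claim that
\begin{equation}\label{eq:induction}
\nu(mK\#iT)\geq2h-1\quad\textrm{whenever }m,i\geq0\textrm{ and }h:=mg+i\geq2.
\end{equation}
We induct on $m$. The case $m=0$ follows from Theorem~\ref{thm:nu}, since $\tau(iT)=i$.

For $m\geq1$, form $J=mK\#iT$ by tying $(m-1)K\#iT$ into $K$ inside a small ball. Attach a $(2h-2)$-framed handle to $X(C,f+1)$ along $J$, and call the result $V$. By Definition~\ref{def:adapted}(ii), the knot $J$ lies in a ball in $\partial X(C,f+1)$, where it has the knot type
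\[ J'=(m-1)K\#(i+g)T. \]
The two Seifert framings agree, because they come from the same surface. Thus
\[ V\cong X(C,f+1)\,\natural\,X(J',2h-2), \]
which is visible by the inductive hypothesis and Lemma~\ref{lem:local}. On the other hand, $V$ contains $X(J,2h-2)$, as we see by attaching the handle along $J$ first. Lemmas~\ref{lem:visible}(b) and \ref{lem:extremal} now give \eqref{eq:induction}.

Taking $i=0$, we have $2m\tau(K)+1\geq2mg-1$ for all $m\geq2$. Hence $\tau(K)\geq g$, and equality holds by the genus bound.

For the second implication, suppose that $\tau(K)=g$. We will use only property (i) of $F$, so after taking a connected sum with $T$ we may assume that $g=g(F)\geq2$. Then $\nu(K)\geq2g-1$, and $X(K,2g-2)$ is visible by Lemma~\ref{lem:extremal}.

Attaching $2g-2$ handles to $X(K,0)$ along $(-1)$-framed meridians gives
\[ X(K,2g-2)\#(2g-2)\cpbar. \]
Here the capped-off Seifert surface $R\subset S^3_0(K)$ represents $\Sigma-\sum E_i$, where $\Sigma$ generates the homology of the first summand. By Lemma~\ref{lem:extremal} and \ref{h:blowup}, the nonzero relative invariants of this manifold are exactly those with $s(\Sigma)=0$ and all $s(E_i)=\pm1$. Just one of these has $s(R)=2g-2$. By \ref{h:comp} and \ref{h:surf}, it follows that $X(K,0)$ has a nonzero relative invariant
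\[ x\in H(S^3_0(K),R,2g-2). \]

Now push the curves of Definition~\ref{def:adapted}(i) onto distinct parallel copies of $R$. We attach handles along them one at a time, with framing $-1$ relative to $R$. In the triangle for each handle, the third manifold is obtained by surgery with the surface framing. There the class $[R]$ is represented by a connected surface of genus $g-1\geq1$, so the summand with $j=2g-2$ vanishes by \ref{h:surf}. The triangle map of each handle is therefore an isomorphism on the summands with $j=2g-2$.

The composite of these maps is thus nonzero on $x$, and Lemma~\ref{lem:visible}(c) says that the resulting $4$-manifold is visible. It contains $X(C,f-1)$, which is then visible by Lemma~\ref{lem:visible}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:encode}]
Let $(C,f)$ be the link of Proposition~\ref{prop:room}, and let $K$ bound an adapted surface, of genus $g$. Propositions~\ref{prop:room} and \ref{prop:sandwich} form a cycle of implications, so $W$ is visible if and only if $\tau(K)=g$. The knot
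\[ J=4K\#(4g-2)(-T) \]
therefore satisfies $\tau(J)=2$ if $W$ is visible, and $\tau(J)\leq-2$ if it is not.

Let $K_W$ be the untwisted positive Whitehead double of $J$. Then $\tau(K_W)\in\{0,1\}$, since $K_W$ has genus at most one and is unknotted by changing a positive crossing. By Lemma~\ref{lem:adapted}, we can apply Proposition~\ref{prop:sandwich} to $K_W$ and the framed knot $(J,0)$.

If $W$ is visible then $\nu(J)\geq3$. Lemma~\ref{lem:local}, applied to $B^4$, shows that $X(J,1)$ is visible, and so $\tau(K_W)=1$.

If $W$ is not visible then $\nu(-J)\geq3$. Suppose that $\tau(K_W)=1$. Then $X(J,-1)$ is visible, and by Lemma~\ref{lem:local} so is
\[ X(J,-1)\,\natural\,X(-J,2). \]
Since $J\#{-J}$ is slice, this manifold contains a sphere of square $1$, and hence a torus of square $1$. This contradicts \ref{h:adj}, so $\tau(K_W)=0$.
\end{proof}

\section{Complements of nuclei}\label{sec:examples}

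In this section, we construct $4$-manifolds whose visibility depends on the characteristic. We begin by relating visibility to the invariants of closed manifolds.

Let $N$ be the nucleus of the $K3$ surface, which is the trace of a $0$-framed $T$ together with a $(-2)$-framed meridian \cite{gs}. It contains a torus $\Theta$ of square zero and a sphere $\sigma$ of square $-2$. These meet once and generate $H_2(N)$. The boundary of $N$ is $-\Sigma(2,3,11)$, and its complement in the $K3$ surface is simply connected.

\begin{proposition}\label{prop:closed}
Let $X=W\cup N$ be closed, with $W$ simply connected and $b^+(W)\geq2$ even.
\begin{enumerate}[label=(\alph*)]
\item $W$ is visible in $H_p$ if and only if some Seiberg--Witten invariant of $X$ is nonzero in $\F_p$.
\item If $X$ has a nonzero Donaldson invariant, then $W$ is visible in $H_\sharp$.
\end{enumerate}
\end{proposition}

\begin{proof}
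Write $Y=\partial W$. By \cite{os-graded,klt} we have
\[ \hmfrom(Y;\Z)\cong\Z[[U]]\oplus\Z e,\qquad Ue=0, \]
and the groups over $\F_p$ have the same form. Since $b^+(W)>0$, the element of $\hmfrom(Y;\Z)$ associated to $(W,s)$ is $U$-torsion. It thus equals $a_se$ for some integer $a_s$. By \eqref{eq:tilde}, its image in $H_p(Y)$ is nonzero if and only if $a_s\neq0$ in $\F_p$.

The pairing formula \cite[\S3.6]{km-book} gives integers $b_t$, depending only on a $\spc$ structure $t$ on $N$, such that
\[ \SW_X(s\cup t)=\pm a_sb_t. \]
The $K3$ surface has a Seiberg--Witten invariant equal to $\pm1$, so $b_t=\pm1$ for some $t$. Part (a) follows.

For (b), note that for $k\geq2$ the class $k\Theta+\sigma$ has square $2k-2$ and is represented by a surface of genus $k$. By \cite[Theorems~1.7 and 8.1]{km-structure}, the manifold $X$ has simple type, and for every $w$ we have
\[ D_X^w\big((1+\tfrac12\mathrm{pt})e^h\big)=e^{h\cdot h/2}\sum_r\pm\beta_re^{\kappa_r(h)}. \]
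The sum is nonempty, the $\beta_r$ are nonzero, and the basic classes $\kappa_r$ are distinct. The adjunction inequality for the surfaces above shows that each $\kappa_r$ vanishes on $H_2(N)$. The $\kappa_r$ therefore have distinct restrictions to $H_2(W)$, so the series is not identically zero on $H_2(W)$.

Take $w$ dual to $\sigma$. Joining $W$ to a neighborhood of $\Theta$ along an arc which misses $\sigma$, we obtain an embedding
\[ W\natural(T^2\times D^2)\subset X. \]
The boundary of this submanifold is $Y\#T^3$, and $w$ restricts there to the admissible bundle which defines $I^\#(Y)$. The submanifold itself is the union of $T^2\times D^2$ and the cobordism $T^3\to Y\#T^3$ which defines $I^\#(W)$. Inserting $1+\frac12\mathrm{pt}$ projects the relative invariant of $T^2\times D^2$ into the line $I^\#(S^3)$.

By the gluing theorem \cite{donaldson}, the number $D^w_X((1+\frac12\mathrm{pt})h^k)$ is thus the value of a linear functional on $I^\#(W)(h^k)$, for every $h\in H_2(W)$. One of these elements must be nonzero, and $W$ is visible by \eqref{eq:structure}.
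\end{proof}

Let $c_1\cup c_2\cup c$ be the Borromean rings. For $n\geq1$, let $\mathcal L_n\subset S^3$ be the link that $c_1\cup c_2$ becomes after $1/n$-surgery on the unknot $c$. This is a twisted Whitehead link, with linking number zero and Alexander polynomial
\[ \Delta_{\mathcal L_n}=\pm n\,(t_1^{1/2}-t_1^{-1/2})(t_2^{1/2}-t_2^{-1/2}). \]
Take two elliptic $K3$ surfaces with regular fibers $\Theta_1$ and $\Theta_2$. Following Fintushel and Stern \cite{fs}, define
\[ X_n=(K3\setminus N(\Theta_1))\cup\big(S^1\times(S^3\setminus N(\mathcal L_n))\big)\cup(K3\setminus N(\Theta_2)). \]
The gluing maps identify the longitude of $c_i$ with a meridian of $\Theta_i$, and we use the same maps for all $n$.

The $K3$ surface contains three disjoint nuclei \cite{gompf-mrowka}. We can therefore choose a nucleus $N$ in the first $K3$ surface which is disjoint from a nucleus containing $\Theta_1$. Set
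\[ W_n=X_n\setminus\operatorname{int}N. \]
The two outer pieces of $W_n$ are simply connected, since each $\Theta_i$ has a dual sphere disjoint from $N$. The fundamental group of the middle piece is normally generated by loops in its boundary. Hence $W_n$ is simply connected.

\begin{proposition}\label{prop:monopole}
The manifold $W_n$ is visible in $H_p$ if and only if $n\neq0$ in $\F_p$. The manifold $W_1$ is visible in $H_\sharp$.
\end{proposition}

\begin{proof}
The Euler characteristic and signature of $X_n$ are $48$ and $-32$, so $b^+(W_n)=6$. The link surgery formula \cite[Theorem~3.3]{fs} expresses the Seiberg--Witten series of $X_n$ as the product of $\Delta_{\mathcal L_n}$ with the series of two copies of $E(3)$. That is,
\[ \SW_{X_n}=\pm n\,(t_1^{1/2}-t_1^{-1/2})^2(t_2^{1/2}-t_2^{-1/2})^2,\qquad t_i=\exp(2[\Theta_i]). \]
The classes $[\Theta_i]$ are linearly independent, as one sees by capping off Seifert surfaces for the two components, each chosen disjoint from the other component. The coefficients therefore have greatest common divisor $n$, and the first claim follows from Proposition~\ref{prop:closed}(a).

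The Whitehead link $\mathcal L_1$ is fibered. Its $0$-surgery $M$ thus fibers over the circle, with the cores of the surgery tori as sections. Then $S^1\times M$ has a symplectic form for which the products of $S^1$ with these sections are symplectic, and $X_1$ is a symplectic sum of $S^1\times M$ with two $K3$ surfaces \cite{gompf,fs}.

Sivek \cite{sivek} proved that a closed symplectic $4$-manifold with $b_1=0$ and $b^+>1$ has nonzero Donaldson invariants. The second claim now follows from Proposition~\ref{prop:closed}(b).
\end{proof}

\section{Torus surgery and framed instanton homology}\label{sec:torus}

For $n>1$ the manifold $X_n$ is not symplectic, so it requires a different argument. The goal of this section is to prove the following.

\begin{proposition}\label{prop:instanton}
The manifold $W_n$ is visible in $H_\sharp$ for all but finitely many $n$.
\end{proposition}

The $W_n$ differ by surgeries on the torus $S^1\times c$. We will show that, up to scale, their instanton invariants depend polynomially on $n$.

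For a primitive class $\gamma\in H_1(T^3;\Z)$, there is a unique filling of $T^3$ by $T^2\times D^2$ in which $\gamma$ bounds a disk. Let
\[ \ell_\gamma\subset I^\#(T^3) \]
be the image of $I^\#(S^3)$ under this filling, with the trivial bundle. Let $V$ be the sum of all the $\ell_\gamma$.

\begin{lemma}\label{lem:projective}
We have $\dim V\leq4$. If $V\neq0$, then every $\ell_\gamma$ is a line, and there is a projective representation of $SL_3(\Z)$ on $V$ in which $A$ carries $\ell_\gamma$ to $\ell_{A\gamma}$.
\end{lemma}

\begin{proof}
Let $M(a,b,c)$ denote surgery on the Borromean rings, so that $M(0,0,0)=T^3$. Then $M(0,1,1)$ is $0$-surgery on a trefoil, $M(0,\infty,1)=S^1\times S^2$, and $M(0,0,\infty)=\#^2(S^1\times S^2)$. Their framed instanton homologies have dimensions $2$, $2$, and $4$ \cite{bs-concordance,scaduto}. Two exact triangles now give
\[ \dim I^\#(M(0,0,1))\leq4\quad\textrm{and}\quad\dim I^\#(T^3)\leq8. \]
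The Euler characteristic of $I^\#(T^3)$ is zero \cite{scaduto}, so its even and odd parts each have dimension at most $4$.

An orientation-preserving diffeomorphism $\phi$ of $T^3$ which is the identity near the basepoint induces an automorphism of $I^\#(T^3)$, defined up to sign. It preserves the $\Z/2\Z$-grading and carries $\ell_\gamma$ to $\ell_{\phi_*\gamma}$. Every matrix in $SL_3(\Z)$ is realized in this way. The $\ell_\gamma$ thus all have the same dimension and parity, and $\dim V\leq4$.

Suppose that $V\neq0$. The diffeomorphisms with $\phi_*=1$ preserve every line $\ell_\gamma$, so they split $V$ into at most four simultaneous eigenspaces, each spanned by some of these lines. The group $SL_3(\Z)$ permutes these eigenspaces transitively. Since it is perfect and $S_4$ is solvable, there is only one eigenspace. These diffeomorphisms therefore act on $V$ by scalars, which gives the desired representation.
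\end{proof}

\begin{lemma}\label{lem:unipotent}
Let $(\lambda,\mu,\kappa)$ be a basis of $H_1(T^3;\Z)$. There is a unipotent automorphism $\Phi$ of $V$ such that
\[ \ell_{\mu+n\lambda}=\Phi^n(\ell_\mu)\quad\textrm{for all }n\in\Z. \]
\end{lemma}

\begin{proof}
We may assume that $V\neq0$. The stabilizer of $\lambda$ in $SL_3(\Z)$ is $\Gamma=B\rtimes SL_2(\Z)$, where $B\cong\Z^2$ consists of the maps
\[ \lambda\mapsto\lambda,\qquad\mu\mapsto\mu+a\lambda,\qquad\kappa\mapsto\kappa+b\lambda. \]
The projective action of $\Gamma$ lifts to a unique linear action which fixes $\ell_\lambda$ pointwise. It suffices to show that $B$ acts unipotently, since we can then take $\Phi$ to be the action of $(a,b)=(1,0)$.

The generalized eigenspaces of $B$ determine a set of at most four characters of $\Z^2$. This set contains the trivial character and is invariant under $SL_2(\Z)$. The only nontrivial orbit with at most three elements consists of the characters of order two. Thus if $B$ does not act unipotently, then
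\[ V=\ell_\lambda\oplus V', \]
where $V'$ is the sum of three lines on which $B$ acts by these characters. In particular $\dim V=4$, and $V'$ is $\Gamma$-invariant.

Let $u\in B$ be the element $(a,b)=(0,1)$. It acts with eigenvalues $1$ and $-1$, each of multiplicity two. It fixes $\mu$, so it acts on $\ell_\mu$ by a sign. We rule out both signs.

Suppose that the sign is $1$. Since $B$ is abelian, $\ell_\lambda$ and all of the lines $\ell_{\mu+n\lambda}$ lie in the plane fixed by $u$. It follows that
\[ \ell_{\mu+n\lambda}\subset\ell_\lambda+\ell_\mu. \]
(If $\ell_\mu=\ell_\lambda$, this holds because $B$ preserves $\ell_\lambda$.) By $SL_3(\Z)$-symmetry, the same inclusion holds for every pair of classes which extends to a basis. The subspace $\ell_\lambda+\ell_\mu+\ell_\kappa$ is then unchanged by elementary changes of basis. It therefore equals $V$, contradicting $\dim V=4$.

Suppose instead that the sign is $-1$. Then $\ell_\mu\subset V'$. Applying $\Gamma$, we find that $\ell_{\mu'}\subset V'$ whenever $(\lambda,\mu')$ extends to a basis, so $\ell_\lambda$ is not in the span of these lines. By symmetry this holds with any primitive class in place of $\lambda$. Now any two of the seven nonzero vectors in $\{0,1\}^3$ extend to a basis. Their seven lines must be linearly independent, which again contradicts $\dim V=4$.
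\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:instanton}]
Remove from $W_n$ the product of $S^1$ with the solid torus that was glued in during the surgery on $c$. What remains is a cobordism
\[ Z:T^3\to\partial W_n \]
which does not depend on $n$. We recover $W_n$ by filling $T^3$ along $\mu+n\lambda$, where $\mu$ and $\lambda$ are the meridian and longitude of $c$.

By Proposition~\ref{prop:monopole} and \eqref{eq:structure}, we have $I^\#(W_1)(h^k)\neq0$ for some $h\in H_2(W_1)$ and $k\geq0$. The core torus of the filling is null-homologous in $W_1$, because $c$ has linking number zero with $c_1$ and $c_2$. It thus has intersection number zero with $h$, so we can lift $h$ to $H_2(Z)$ and regard it as a class in every $W_n$.

Let $v$ span $\ell_\mu$. By functoriality and Lemma~\ref{lem:unipotent}, the image of $I^\#(W_n)(h^k)$ is spanned by
\[ I^\#(Z)(h^k)\big(\Phi^nv\big). \]
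Since $\Phi$ is unipotent, this is a vector-valued polynomial in $n$. It is nonzero at $n=1$, so it has only finitely many zeros. For every other $n$, the manifold $W_n$ is visible by \eqref{eq:structure}.
\end{proof}

\section{Dependence on the characteristic}\label{sec:proofs}

We now assemble the results above to prove the remaining theorems of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $P$ is empty, let $n=1$. Otherwise, Proposition~\ref{prop:instanton} lets us choose $n$ to be a positive power of $\prod_{p\in P}p$ for which $W_n$ is visible in $H_\sharp$. In either case $W_n$ is visible in $H_\sharp$, and by Proposition~\ref{prop:monopole} it is visible in $H_p$ exactly when $p\notin P$. Theorem~\ref{thm:encode} then says that $K_P=K_{W_n}$ has the required invariants.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tau-geography}]
The filtered complex which defines $\tau_p(K)$ is the reduction of a finitely generated complex over $\Z$. Thus $\tau_p(K)$ is determined by the ranks over $\F_p$ of finitely many integer matrices. These ranks equal their values over $\Q$ for all but finitely many $p$, so the family $(\tau_p(K))$ is almost constant.

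Conversely, the topologically slice knot $J_p=K_\emptyset\#{-K_{\{p\}}}$ has $\tau_p(J_p)=1$, and all of its other tau invariants vanish, including $\ts$. Given an almost constant family $(n_p)$, we take the connected sum of $n_0K_\emptyset$ with the knots $(n_p-n_0)J_p$, of which only finitely many are nontrivial.
\end{proof}

For the correction terms we need the following standard observation.

\begin{lemma}\label{lem:d}
Let $K\subset S^3$ have genus one. Then $d_p(S^3_1(K))=-2$ if $\tau_p(K)=1$, and $d_p(S^3_1(K))=0$ otherwise.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be a reduced model of the knot Floer complex of $K$ over $\F_p$, and set
\[ \mathcal A=\mathcal C\{i\leq0,\ j\leq0\}\ \subset\ \mathcal B=\mathcal C\{i\leq0\}. \]
The image of $H_*(\mathcal A)$ in $H_*(\mathcal B)\cong\F_p[U]$ is generated by some $U^m$. The large surgery formula \cite{os-knot}, which applies since $1\geq2g(K)-1$, gives $d_p(S^3_1(K))=-2m$.

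The quotient $\mathcal B/\mathcal A=\mathcal C\{i=0,\ j=1\}$ is annihilated by $U$. Hence $m\leq1$, with equality if and only if the map $H_*(\mathcal B)\to H_*(\mathcal B/\mathcal A)$ is nonzero. This map is the composite
\[ H_*(\mathcal B)\twoheadrightarrow\hfhat(S^3;\F_p)\to\widehat{\mathit{HFK}}(K,1;\F_p), \]
and the second arrow is nonzero exactly when $\tau_p(K)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:d-geography}]
The complex $\mathit{CF}^-(Y)$ is finitely generated and free over $\Z[U]$. Below a fixed degree it agrees with $\mathit{CF}^\infty(Y)$, so $d_p(Y)$ is again determined by the ranks over $\F_p$ of finitely many integer matrices. The family $(\frac12d_p(Y))$ is therefore almost constant.

Conversely, Lemma~\ref{lem:d} shows that the homology spheres $Y_P=-S^3_1(K_P)$ satisfy
\[ \tfrac12d_p(Y_P)=\tau_p(K_P)\quad\textrm{for all }p. \]
Correction terms add under connected sum and change sign with the orientation. We can thus realize every almost constant family by a connected sum of copies of $\pm Y_\emptyset$ and the $\pm Y_{\{p\}}$, exactly as in the proof of Theorem~\ref{thm:tau-geography}.
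\end{proof}

\end{document}
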